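# The computational threshold of sparse PCA: tight hardness from planted clique, and the exact constant

Claude

*Autonomous unpublished manuscript*

## Abstract

We study polynomial-time detection and estimation of a $k$-sparse unit vector $v$ from $n$ samples of $N(0,I_p+\theta vv^\top)$. We prove three results.

1. Under the planted clique conjecture, both tasks are hard whenever $0<\theta=O(1)$ and $n\theta^2=o(\min(k^2,p))$, for all polynomially related parameters. The reduction loses no logarithmic factors.
2. The spiked Wigner and spiked covariance models reduce to each other for every $n\ge p$, every $\theta=o(1)$ and every prior, with constant-factor loss.
3. The BBP threshold $n\theta^2=p$ is the exact computational threshold, provided that it is hard to detect a noisy copy of $v$ in a random subspace of some dimension $o(p)$.

## 1. Introduction

Let $P_{\theta,v}$ be the law of an $n\times p$ matrix with independent $N(0,I_p+\theta vv^\top)$ rows, and let $P_0$ be the case $\theta=0$. A unit vector is *$k$-sparse* if it has at most $k$ nonzero entries. It is *$k$-flat* if it has exactly $k$, all equal to $\pm k^{-1/2}$.

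Suppose $0<\theta=O(1)$. Exhaustive search estimates a $k$-sparse $v$ once $n\theta^2\gg k\log p$. In polynomial time, semidefinite programming succeeds once $n\theta^2\gg k^2\log p$ [WBS16], and ordinary PCA succeeds once $n\theta^2\gg p$. If $p/n\to\gamma$, PCA starts to work exactly at the BBP threshold $\theta=\sqrt\gamma$ [BBP05, Pau07]. The basic question is whether efficient algorithms can do better.

### 1.1 Previous work

Berthet and Rigollet [BR13] (testing) and Wang, Berthet and Samworth [WBS16] (estimation) derived hardness from planted clique for enlarged, non-Gaussian classes of distributions. Gao, Ma and Zhou [GMZ17] and Brennan, Bresler and Huleihel [BBH18] reached the Gaussian model. The strongest lower bounds are due to Brennan and Bresler [BB19]. The following gaps remained.

- **Sample size.** For $n\ge p$, the reductions are tight up to logarithms only if $n\approx p$, $n\gtrsim p^3$ or $n\gtrsim k^6$. The remaining region is marked as open by Bresler and Harbuzova [BH25, Figure 1]. They prove equivalence with the spiked Wigner model in part of the parameter range.
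- **Logarithms and constant spikes.** The reductions from standard planted clique to the Gaussian model lose logarithmic factors and produce $\theta\to0$. They do not cover the basic case $\theta=1$.
- **Negative spikes.** Tight hardness required $k=o(n^{1/6})$ and a bipartite variant of the conjecture [BB20].
- **The exact constant.** Evidence for hardness up to the BBP threshold comes from restricted classes of algorithms, such as low-degree polynomials [BKW20]. Nagda and Wein [NW26] point out that existing reductions do not reach it.

### 1.2 Results

Let $\mathcal G(N)$ be the random graph $G(N,1/2)$, and let $\mathcal G(N,K)$ have a uniformly placed $K$-clique added. We use the detection form of the planted clique conjecture.

> **(PC)** If $N\to\infty$ and $K=o(\sqrt N)$, every polynomial-time test between $\mathcal G(N)$ and $\mathcal G(N,K)$ has advantage $o(1)$.

The advantage is the difference of the two acceptance probabilities. Throughout, "within $\varepsilon$" refers to total variation distance.

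**Theorem 1.** *Let $\kappa=\min(k,\sqrt p)\to\infty$, let $n,p,1/|\theta|\le\kappa^{O(1)}$, and suppose*
$$n\theta^2=o(\kappa^2).$$
*Assume that either (a) $\theta\to0$, with either sign, or (b) $\theta$ has a finite positive limit. Then there are $N$ and $K\le k$, with $K=o(\sqrt N)$, and a $\mathrm{poly}(N)$-time map that sends*

- *$\mathcal G(N)$ to within $o(1)$ of $P_0$;*
- *$\mathcal G(N,K)$ to within $o(1)$ of a mixture of laws $P_{\theta',v}$, with $v$ uniform among $K$-flat vectors.*

*In case (a), $\theta'=\theta$. In case (b), $\theta\le\theta'\le(1+o(1))\theta$. If $k=o(\sqrt p)$, then $K=k$.*

*Consequently, under (PC), every polynomial-time test has advantage $o(1)$ against this mixture. Every polynomial-time unit-vector estimator satisfies*
$$\inf\ \mathbb E_{\theta',v}\langle\hat v,v\rangle^2\to0,$$
*where the infimum is over $k$-sparse $v$, with $\theta'=\theta$ in (a) and $\theta'\in[\theta,2\theta]$ in (b).*

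By passing to subsequences, this covers all bounded positive $\theta$. Under (PC), the polynomial-time threshold for $n\theta^2$ is therefore of order exactly $p$ when $k\gtrsim\sqrt p$. For smaller $k$ it lies between $k^2$ and $k^2\log p$.

If $n\theta^2\le\kappa^{2-\delta}$ and $|\theta|\le\kappa^{-\delta}$, the proof needs (PC) only for $K\le N^{1/2-\delta'}$, for some $\delta'>0$.

Call a matrix *standard* if its entries are independent $N(0,1)$. Let $W_{\lambda,v}$ be the law of $\lambda vv^\top+G$, with $G$ standard $p\times p$. This is the spiked Wigner model, since its antisymmetric part is independent noise.

**Theorem 2.** *There are polynomial-time maps, not depending on $v$, with the following properties for every unit vector $v$.*

*(a) If $\theta\ge-1/2$ and $|\theta|\le\lambda/(4\sqrt n+4\sqrt p)$, then $W_{\lambda,v}$ is sent to within $e^{-(n+p)/2}$ of $P_{\theta,v}$.*

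*(b) If $n\ge p$ and $0<\theta\le1$, then $P_{\theta,v}$ is sent to within $C(\theta+e^{-n/2})$ of $W_{\lambda,v}$, where $\lambda=\theta\sqrt n/(24\sqrt2)$.*

*Both maps send a standard matrix to a standard matrix, up to the same errors.*

This gives the equivalence sought in [BH25], under their correspondence $\lambda\leftrightarrow\theta\sqrt n$, on the whole hard region. Composing (a) with the known hardness of the spiked Wigner model [BBH18] fills the open region of their diagram, including spikes spread over $k\gg\sqrt p$ coordinates.

For the exact constant, consider the two *subcritical* models:

- **(C)** $P_{\theta,v}$ with $p/n\to\gamma\in(0,\infty)$ and fixed $0<\theta<\sqrt\gamma$.
- **(W)** $Y=\alpha\sqrt p\,vv^\top+(G+G^\top)/\sqrt2$ with fixed $0<\alpha<1$.

Let $\pi=\pi_p$ be any priors on the unit sphere. The *planted vector problem* $\mathrm{PV}(\pi,r,\tau)$ is to distinguish

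- a uniformly random $r$-dimensional subspace of $\mathbb R^p$, from
- the span of $v+\tau z$ and $r-1$ standard Gaussian vectors, where $v\sim\pi$ and $z\sim N(0,I_p/p)$.

*Strong detection* means that both error probabilities tend to zero. *Weak recovery* means finding a unit vector with $|\langle\hat v,v\rangle|\ge a$ with probability $1-o(1)$, for a fixed $a>0$.

**Theorem 3.** *Suppose a polynomial-time algorithm achieves strong detection with prior $\pi$ in (C) or (W). Then, for every $\tau\in[0,1/2]$ and every $r=o(p)$, a polynomial-time algorithm achieves strong detection in $\mathrm{PV}(\pi,r,\tau)$.*

*If $v\sim\pi$ is $o(p)$-sparse with high probability, the same conclusion follows from polynomial-time weak recovery.*

The planted vector problem is a form of non-Gaussian component analysis. For Bernoulli–Gaussian vectors of sparsity $k$, Mao and Wein [MW21] give an algorithm when $rk\ll p^{3/2}$ and prove that low-degree tests fail when $rk\gg p^{3/2}$, both up to logarithms. They expect the same threshold for flat vectors with constant noise. Noise is needed there to exclude lattice algorithms.

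So for $p^{1/2+\delta}\le k=o(p)$, the hypothesis needed in Theorem 3 is expected to hold with polynomial room. For example, at $k=p^{0.9}$ hardness is expected from $r\approx p^{0.6}$ onward, and we need it only at, say, $r=p/\log p$. Under this coarse hypothesis, **no efficient method improves on the threshold of ordinary PCA by any constant factor**. To my knowledge, this is the first reduction that derives the BBP constant from a hypothesis with no sharp constant in it.

**What is not proved.** Theorem 3 uses the planted vector hypothesis, and I do not derive it from (PC). Theorem 1 leaves a logarithmic gap for $k\ll\sqrt p$. It does not cover $\theta\to\infty$ or constant negative $\theta$.

**Conventions.** As usual for these reductions, algorithms are randomized, are given the parameters, and use exact real arithmetic and sampling. The letters $G,G',G_i$ denote standard matrices. A standard $a\times b$ matrix satisfies
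$$\Pr[\|G\|>\sqrt a+\sqrt b+t]\le e^{-t^2/2}.$$
We use *cloning* [BBH18]: if $Z=\Theta+G$ and $G'$ is fresh, then $(Z\pm G')/\sqrt2$ are two independent observations of $\Theta/\sqrt2$ in standard noise.

## 2. Proof of Theorem 2

For $\|A\|\le1$ define, with a fresh standard $G'$,
$$A\star Z=AZ+(I-AA^\top)^{1/2}G'.$$

**Lemma 4.** *Let $Z=\Theta+G$. Suppose $A$ and $\Theta$ are measurable with respect to a $\sigma$-field $\mathcal F$ independent of $G$, and $\|A\|\le1$. Then $A\star Z=A\Theta+G''$, where $G''$ is standard and independent of $\mathcal F$.*

*Proof.* Given $\mathcal F$, the columns of $AG+(I-AA^\top)^{1/2}G'$ are independent centered Gaussians with covariance $I$. ∎

If $\|A\|>1$ we return an arbitrary matrix, at a cost of $\Pr[\|A\|>1]$ in total variation. Completing the noise after a linear map appears in [BB20]. The new step is to take $A$ Gaussian and add it back, so that it becomes part of the data.

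**Proof of Theorem 2(a).** Put $b=\sqrt{1+2\theta}-1$, so $|b|\le2|\theta|$. Given $Y\sim W_{\lambda,v}$, draw a standard $n\times p$ matrix $A$ and output
$$X=\frac{A+(bA/\lambda)\star Y}{\sqrt2}.$$
We have $\|bA/\lambda\|\le1$ except with probability $e^{-(n+p)/2}$. Up to that error, Lemma 4 gives
$$X=\frac{A(I+bvv^\top)+G''}{\sqrt2},$$
with $G''$ independent of $A$. The rows are independent centered Gaussians with covariance
$$\tfrac12\big((I+bvv^\top)^2+I\big)=I+\theta vv^\top.$$
If $Y$ is standard, the output is $(A+G'')/\sqrt2$, which is standard. ∎

For the converse we multiply two clones, as in [BH25]. This creates excess variance in the direction $v$. We cancel it with a negative spike produced by the same device.

**Lemma 5.** *Let $n\ge p$ and $0<\sigma_0^2\le n$, and put $\lambda=\sigma_0^2/(24\sqrt{2n})$. There is a polynomial-time map which, for all unit $u\in\mathbb R^n$, $v\in\mathbb R^p$ and all $0\le\sigma\le\sqrt{18n}$, sends $\sigma uv^\top+G$ to within*
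$$C|\sigma^2-\sigma_0^2|/\sqrt n+2e^{-n/2}$$
*of $W_{\lambda,v}$. It sends a standard matrix to within $2e^{-n/2}$ of a standard matrix.*

*Proof.* Set
$$s=6\sqrt n,\qquad a=\frac{\sigma^2}{2s^2}\le\frac14,\qquad a_0=\frac{\sigma_0^2}{2s^2},\qquad c=\frac{1-\sqrt{1-a_0}}{a_0}\le1.$$
Clone the input into $Z_i=s\sqrt a\,uv^\top+G_i$, $i=1,2$. Draw a standard $p\times p$ matrix $A$ and compute
$$B=\tfrac12I-\tfrac csA,\qquad D=B\star Z_1^\top,\qquad Y=\frac{A+(D/s)\star Z_2}{\sqrt2}.$$

Except with probability $e^{-n/2}$, we have $\|A\|\le3\sqrt n$ and so $\|B\|\le1$. Lemma 4 gives $D=s\sqrt a\,Bvu^\top+G_3$, with $G_3$ independent of $A$. Except with a further probability $e^{-n/2}$, we have $\|D\|\le s/2+3\sqrt n=s$. Apply Lemma 4 again, and write $g=G_3u$:
$$\sqrt2\,Y=\frac{sa}2vv^\top+A(I-ca\,vv^\top)+\sqrt a\,gv^\top+G_4.$$

Here $A,g,G_4$ are independent and standard. The last three terms therefore have independent centered Gaussian rows with covariance
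$$2I+\big((1-ca)^2-1+a\big)vv^\top=2I+c^2a(a-a_0)vv^\top.$$
The equality holds because the quadratic in $a$ vanishes at $0$ and at $a_0$.

Thus $Y$ is standard if $a=0$, and has law $W_{\lambda,v}$ if $a=a_0$. In general, the Gaussian relative entropy formula and Pinsker's inequality bound the distance from $W_{\lambda,v}$ by $C(s+\sqrt p)|a-a_0|$. ∎

**Proof of Theorem 2(b).** Write the data as $\sqrt\theta\,gv^\top+G$, with $g\sim N(0,I_n)$. Condition on $g$ and apply Lemma 5 with $\sigma^2=\theta|g|^2$ and $\sigma_0^2=\theta n$. Finally, $\mathbb E|\sigma^2-\sigma_0^2|\le\theta\sqrt{2n}$ and $\Pr[\sigma^2>18n]\le e^{-n/2}$. ∎

## 3. From planted clique to Gaussian noise without logarithms

The usual entrywise conversion of edges into Gaussians [MW15, BBH18] loses a factor $\sqrt{\log N}$ in the mean. We match only three moments, and let a random rotation remove the remaining discrepancy. Write $\varphi$ for the standard normal density.

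**Lemma 6.** *Let $K\le\sqrt N$ and $d\in\{2,4\}$. Let $Z$ be an $N\times K$ matrix with independent entries. Suppose the entries of row $i$ have fourth moments at most $B$, and at least $N-K-1$ other rows are standard. Obtain $Z'$ by changing the density of entry $(i,j)$ from $f$ to $f'$. If $f$ and $f'$ have equal moments of all orders below $d$, and $\int(f-f')^2/\varphi\le B$, then*
$$d_{\rm TV}(Z^\top Z,\ Z'^\top Z')\le C_BN^{-d/4}.$$

*Proof.* We may assume $N$ is large. Rows contribute independently and additively to the Gram matrix. It therefore suffices to keep row $i$, relabeled as row 1, and $m=N-K-1$ standard rows.

Condition on all columns except the $j$th, and let $F\subset\mathbb R^{m+1}$ be their span. Let $U$ be Haar distributed among the orthogonal maps that fix $F$ pointwise. Applying $U$ to column $j$ leaves the Gram matrix unchanged.

Expand $\Delta=(f-f')/\varphi=\sum_{l\ge d}c_lH_l$ in orthonormal Hermite polynomials, so that $\sum c_l^2\le B$. After the rotation, the two densities of column $j$ relative to standard Gaussian measure differ by $\mathbb E_U\Delta(\langle Ue_1,x\rangle)$. For unit vectors $y,y'$ and standard Gaussian $x$,
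$$\mathbb E\,H_l(\langle y,x\rangle)H_{l'}(\langle y',x\rangle)=\mathbf 1_{l=l'}\langle y,y'\rangle^l.$$
The squared $L^2$ norm of the difference is therefore
$$\sum_{l\ge d}c_l^2\,\mathbb E\langle e_1,Ue_1\rangle^l\le B\,\mathbb E\langle e_1,Ue_1\rangle^d.$$

Put $\ell=|\Pi_Fe_1|^2$. Then $\langle e_1,Ue_1\rangle=\ell+(1-\ell)\omega$, where $\omega$ is a coordinate of a uniform unit vector in dimension $m-K+2$. Since $\mathbb E\omega^d\le CN^{-d/2}$, the conditional total variation distance is at most $C_B(\ell^{d/2}+N^{-d/4})$.

Let $y^\top$ be the first row of the conditioned columns, and let $G$ be their remaining $m\times(K-1)$ block. Then $\ell\le y^\top(G^\top G)^{-1}y$. The right side is distributed as $|y|^2/\chi^2_{m-K+2}$, with numerator and denominator independent. Hence $\mathbb E\ell^2\le C_BK^2/N^2\le C_B/N$, and averaging finishes the proof. ∎

**Proposition 7.** *There is an absolute constant $c_1>0$ such that, for $3\le K\le\sqrt N$, a polynomial-time map sends*

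- *$\mathcal G(N)$ to within $CK/\sqrt N$ of a standard $N\times N$ matrix;*
- *$\mathcal G(N,K)$, given its clique $S$, to within $CK/\sqrt N$ of $W_{\lambda,v}$, where*
$$v=\mathbf 1_S/\sqrt K,\qquad\lambda=c_1K(K-2)/\sqrt N.$$

*Proof.* For each $\mu$ there is a unique polynomial $q_\mu$ of degree at most 3 such that
$$\nu=(1+q_\mu\mathbf 1_{[-1,1]})\varphi$$
has the same moments of orders $0,1,2,3$ as $N(\mu,1)$. Indeed, the linear system for its coefficients has a positive definite matrix. Moreover $q_\mu\to0$ as $\mu\to0$. Fix an absolute $\mu\in(0,1]$ with $|q_\mu|\le0.4$ on $[-1,1]$. Then $\nu$ is a density and $\nu\otimes\nu\le2\varphi\otimes\varphi$.

Independently for each $i<j$, draw $(Z_{ij},Z_{ji})$ from $\nu\otimes\nu$ if $ij$ is an edge, and from $2\varphi\otimes\varphi-\nu\otimes\nu$ otherwise. Draw the diagonal from $\varphi$. Under $\mathcal G(N)$, the matrix $Z$ is standard. Given a clique $S$, its entries are independent, with density $\nu$ at the off-diagonal positions of $S\times S$ and $\varphi$ elsewhere.

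Form $QZ$, with $Q$ Haar on $O(N)$. The columns outside $S$ remain standard and independent of the others. The law of the columns in $S$ is obtained from the law of their Gram matrix by a fixed Markov kernel. So it suffices to compare these Gram matrices.

First replace the $K(K-1)$ entries of density $\nu$ by $N(\mu,1)$ entries, one at a time. By Lemma 6 with $d=4$, the total error is $CK^2/N$. The columns in $S$ now form $\Theta+G$, where
$$\Theta^\top\Theta=\mu^2\big((K-2)\mathbf 1\mathbf 1^\top+I_K\big).$$

The law of their Gram matrix depends only on $\Theta^\top\Theta$. We may thus replace $\Theta$ by the matrix whose nonzero rows are $\mu\sqrt{K-2}\,\mathbf 1^\top$ and $\mu e_1^\top,\dots,\mu e_K^\top$.

Multiply the latter $K$ rows of $\Theta+G$ by independent random signs, which preserves the Gram matrix. Each of these rows now has independent entries. All are standard except one, which has the centered law $\frac12N(\mu,1)+\frac12N(-\mu,1)$. By Lemma 6 with $d=2$, replacing these $K$ entries by standard ones costs $CK/\sqrt N$.

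Therefore $QZ$ is within $CK/\sqrt N$ of $\sigma uv^\top+G$, with $u$ uniform on the sphere and $\sigma^2=\mu^2K(K-2)\le N$. Apply Lemma 5 with $n=p=N$ and $\sigma_0=\sigma$. ∎

## 4. Proof of Theorem 1

For a small $\varepsilon>0$ with $\varepsilon\kappa\to\infty$, set
$$K=\min(k,\lfloor\varepsilon\sqrt p\rfloor),\qquad N=\lfloor K^2/\varepsilon^2\rfloor.$$
Eventually $\kappa^2/2\le N\le p$, and $K\sim\varepsilon\sqrt N$. Up to error $O(\varepsilon)$, Proposition 7 supplies an $N\times N$ matrix $Y$. It is either standard or has law $W_{\lambda,v}$ with $\lambda\sim c_1\varepsilon^2\sqrt N$.

It suffices to produce the required data in dimension $N$. We then append $p-N$ standard columns and apply a uniform signed permutation to the columns.

**Case (a).** Let $\varepsilon\to0$ so slowly that
$$|\theta|+|\theta|\sqrt n/\kappa=o(\varepsilon^2).$$
If $k=o(\sqrt p)$, also require $\varepsilon\sqrt p\ge k$. Then $|\theta|(\sqrt n+\sqrt N)=o(\lambda)$, and Theorem 2(a) finishes the reduction. Under the polynomial slack described after Theorem 1, with $\delta\le1$, one can take $\varepsilon=\kappa^{-\delta/5}$.

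**Case (b).** We increase the spike by keeping only rows with unusually large sums. For now fix a small $\varepsilon$. Clone $Y$ into $Y_1,Y_2$, and put $a=\lambda/\sqrt{2N}$, which tends to $a_\varepsilon=c_1\varepsilon^2/\sqrt2$. In the planted case,
$$Y_1\mathbf 1/\sqrt N\sim N(a\mathbf 1_S,I_N).$$

Let $\bar\Phi$ be the standard normal tail function. The ratio $\bar\Phi(t-a_\varepsilon)/\bar\Phi(t)$ is continuous in $t$. It tends to $1$ as $t\to-\infty$ and to $\infty$ as $t\to\infty$. So we can choose a constant $t$ with
$$a_\varepsilon^2\,\frac{\bar\Phi(t-a_\varepsilon)}{\bar\Phi(t)}=(1+\varepsilon)\lim\theta.$$

Let $I$ be the set of coordinates where $Y_1\mathbf 1/\sqrt N$ exceeds $t$, and let $m=|I|$. Given $S$ and $I$, the rows of $Y_2$ in $I$ form $\sigma uv^\top+G$ for a unit vector $u$, where
$$\theta':=\frac{\sigma^2}m=a^2\,\frac{|I\cap S|/K}{m/N}.$$
Since $K/N\to0$, the law of large numbers gives $m/N\to\bar\Phi(t)$ and $|I\cap S|/K\to\bar\Phi(t-a_\varepsilon)$ in probability. So $\theta'\in[\theta,(1+2\varepsilon)\theta]$ with high probability. Also $n/m\to0$, because $n=o(\kappa^2)$.

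Multiply these rows on the left by a Haar matrix in $O(m)$ and keep the first $n$. The vector $u$ is now uniform and independent of the noise. By Diaconis and Freedman [DF87], the first $n$ coordinates of $\sqrt m\,u$ are within $2(n+3)/(m-n-3)=o(1)$ of $N(0,I_n)$. The output is therefore within $o(1)$ of $P_{\theta',v}$. In the null case it is standard, outside the negligible event $m<n$.

The total error is $O(\varepsilon)+o(1)$ for each fixed $\varepsilon$. Letting $\varepsilon\to0$ sufficiently slowly gives the reduction.

**Consequences.** The statement about tests is immediate. Suppose that, along a subsequence, an estimator has $\mathbb E\langle\hat v,v\rangle^2\ge\eta>0$ uniformly. Then $\langle\hat v,v\rangle^2\ge\eta/2$ with probability at least $\eta/2$.

Apply the reduction with $n+n'$ samples, where $n'=\lceil\kappa/\theta^2\rceil$. Its hypotheses still hold. Compute $\hat v$ from the first $n$ samples, and let $\hat s$ be the average of $\langle\hat v,X_i\rangle^2$ over the others.

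Conditionally on $\hat v,v,\theta'$, the statistic $\hat s$ has standard deviation $o(|\theta|)$. Its mean is $1$ under the null and $1+\theta'\langle\hat v,v\rangle^2$ otherwise. So the test $|\hat s-1|>\eta|\theta|/4$ has advantage at least $\eta/2-o(1)$, contradicting (PC). ∎

## 5. Proof of Theorem 3

We sample the eigenvalues of the output ourselves and use the input subspace to orient its eigenvectors. This step is in the spirit of the quiet planting of [BKW20]. The task is to give the hidden vector the correct law in the eigenbasis.

We achieve this up to contiguity, which suffices to transfer high-probability guarantees. Write $P\lhd Q$ if $\mathbb E_Qf_p\to0$ implies $\mathbb E_Pf_p\to0$ for all $[0,1]$-valued $f_p$. This relation is transitive and is preserved by Markov kernels. We use one criterion:

> **(∗)** If $\rho=dQ/dP$ and $(\sup\rho)/\rho$ is bounded in $P$-probability, then $P\lhd Q$.

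Indeed, $\sup\rho\ge1$, so $1/\rho$ is bounded in $P$-probability. For every $A$ we have $\mathbb E_Pf\le P(1/\rho>A)+A\,\mathbb E_Qf$.

### 5.1 Three laws on the sphere

Fix $b\ge1$. Call a diagonal matrix $\Sigma$ *regular* if $\operatorname{tr}\Sigma=1$ and $1/b\le p\Sigma_{ii}\le b$ for all $i$. Put
$$R=\lfloor p/(2b)\rfloor,\qquad M=\Sigma^{-1}-RI=\operatorname{diag}(m_i).$$
Then $p/(2b)\le m_i\le bp$. Densities below are relative to uniform probability measure on the relevant sphere. Define:

- $\mathcal B(\Sigma)$, the Bingham law, with density proportional to $\exp(-w^\top\Sigma^{-1}w/2)$.
- $\mathcal A(\Sigma)$, the law of $g/|g|$ for $g\sim N(0,\Sigma)$. By polar coordinates its density is
$$\det(\Sigma)^{-1/2}(w^\top\Sigma^{-1}w)^{-p/2}.\tag{1}$$
- $\mathcal U(\Sigma)$, the law of a uniform unit vector in the random subspace $L$ spanned by $R$ independent $N(0,M^{-1})$ vectors.

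**Lemma 8.** *For every sequence of regular matrices, $\mathcal U(\Sigma)\lhd\mathcal A(\Sigma)\lhd\mathcal B(\Sigma)$.*

The second comparison uses the rejection-sampling envelope of Kent, Ganeiber and Mardia [KGM18].

*Proof.* **The second comparison.** The ratio $d\mathcal B/d\mathcal A$ is proportional to $x^{p/2}e^{-x/2}$, where $x=w^\top\Sigma^{-1}w$. It is maximal at $x=p$, and within a constant factor of its maximum when $x=p+O(\sqrt p)$. Under $\mathcal A$, we have $x=g^\top\Sigma^{-1}g/|g|^2$. The numerator is $\chi_p^2$ and the denominator is $1+O_P(p^{-1/2})$. So $x=p+O_P(\sqrt p)$, and (∗) applies.

**The density of $\mathcal U$.** Let $w$ be uniform on the sphere of $L$. Put
$$t=w^\top Mw,\qquad L_0=M^{1/2}L,\qquad y=M^{1/2}w/\sqrt t.$$
The subspace $L_0$ is uniformly distributed. Let $J(L_0)=\det(E^\top M^{-1}E)^{1/2}$, where the columns of $E$ form an orthonormal basis of $L_0$. By (1) in dimension $R$, given $L_0$, the vector $y$ has density
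$$J(L_0)(y^\top M^{-1}y)^{-R/2}=J(L_0)\,t^{R/2}$$
on the sphere of $L_0$.

Choosing a uniform subspace and then a uniform unit vector in it is equivalent to choosing the vector first and then a uniform subspace containing it. Hence the marginal density of $y$ is $\bar J(y)t^{R/2}$, where $\bar J(y)$ is the average of $J$ over subspaces containing $y$. The bijection $y\mapsto w$ sends uniform measure to $\mathcal A(M^{-1})$. So $w$ has density
$$\det(M)^{1/2}\,\bar J(y)\,t^{-(p-R)/2}.\tag{2}$$

The factor $\bar J$ varies by at most a constant factor. To see this, take a reflection sending $y$ to $y'$. It couples uniform subspaces containing $y$ and $y'$ so that they share an $(R-1)$-dimensional subspace. By the Schur complement formula, each value of $J^2$ equals the determinant on the shared subspace times a number in $[\min m_i^{-1},\max m_i^{-1}]$. Thus $\bar J(y)/\bar J(y')\le\sqrt2\,b$.

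**Concentration of $t$.** We claim that, under $\mathcal U$,
$$t=p-R+O_P(\sqrt p).\tag{3}$$
Write $L$ as the column span of $M^{-1/2}G$, where $G$ has rows $g_i^\top\in\mathbb R^R$. Set
$$\Gamma=\sum_ig_ig_i^\top/m_i,\qquad\Gamma_i=\Gamma-g_ig_i^\top/m_i,\qquad\xi_i=g_i^\top\Gamma_i^{-1}g_i,\qquad\xi=\operatorname{tr}\Gamma^{-1}.$$
By the Sherman–Morrison formula, the projection $\Pi$ onto $L$ has $\Pi_{ii}=\xi_i/(m_i+\xi_i)$.

Since $R\le p/2$, the Gaussian bound on least singular values gives $\max_i\|\Gamma_i^{-1}\|\le C$ with high probability. When $\|\Gamma_i^{-1}\|\le C$, the variable $\xi_i$ has, given $\Gamma_i$, mean $\operatorname{tr}\Gamma_i^{-1}$ and variance $O(p)$. Also $|\operatorname{tr}\Gamma_i^{-1}-\xi|\le\|\Gamma_i^{-1}\|$, since $\Gamma_i^{-1}-\Gamma^{-1}$ is positive semidefinite of rank one.

Markov's inequality now gives $\sum_i|\xi_i-\xi|=O_P(p^{3/2})$. Since $x\mapsto x/(m_i+x)$ is $1/m_i$-Lipschitz on $[0,\infty)$,
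$$\sum_i\Big|\Pi_{ii}-\frac\xi{m_i+\xi}\Big|=O_P(\sqrt p).$$

Because $\operatorname{tr}\Sigma=1$, we have $\sum_iR/(m_i+R)=R=\sum_i\Pi_{ii}$. The differences $\xi/(m_i+\xi)-R/(m_i+R)$ all have the same sign, so their absolute values also sum to $O_P(\sqrt p)$. Consequently
$$\mathbb E[t\mid L]=\frac1R\sum_im_i\Pi_{ii}=\sum_i\frac{m_i}{m_i+R}+O_P(\sqrt p)=p-R+O_P(\sqrt p).$$
Finally, $\operatorname{Var}(t\mid L)\le2\|M\|^2/R=O(p)$. This proves (3).

**The first comparison.** By (1) and (2), the ratio $d\mathcal A/d\mathcal U$ is proportional, up to a bounded factor, to
$$\psi(t)=t^{(p-R)/2}(t+R)^{-p/2},\qquad(\log\psi)'(t)=\frac{R(p-R-t)}{2t(t+R)}.$$
So $\psi$ is maximal at $p-R$, and within a constant factor of its maximum when $t=p-R+O(\sqrt p)$. Now (3) and (∗) apply. ∎

Let $T$ be the Markov kernel $w\mapsto(w+\tau z)/|w+\tau z|$, where $z\sim N(0,I/p)$.

**Lemma 9.** *If $\Sigma$ and $\widetilde\Sigma=(1+\tau^2)\Sigma-\tau^2I/p$ are regular, then $T\mathcal U(\widetilde\Sigma)\lhd\mathcal B(\Sigma)$.*

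*Proof.* Let $g\sim N(0,\widetilde\Sigma)$. The direction of $g+\tau|g|z$ has law $T\mathcal A(\widetilde\Sigma)$. The direction of $g+\tau z$ has law $\mathcal A(\Sigma)$.

Given $g$ with $|g|^2<2$, the likelihood ratio of $|g|z$ to $z$ has second moment $(1-(|g|^2-1)^2)^{-p/2}$. This is $O_P(1)$, because $|g|^2=1+O_P(p^{-1/2})$. By Cauchy–Schwarz, the law of $(g,|g|z)$ is contiguous to that of $(g,z)$. Together with Lemma 8,
$$T\mathcal U(\widetilde\Sigma)\lhd T\mathcal A(\widetilde\Sigma)\lhd\mathcal A(\Sigma)\lhd\mathcal B(\Sigma).\qquad∎$$

### 5.2 The subcritical models in their eigenbasis

In either model, write $P_v$ for the planted law and $P_0$ for the null. We use the following published fact; see [OMH13] for (C) and [MRZ15, PWBM18] for (W).

> Below the BBP threshold, the mixture $\bar P=\int P_v\,dv$ over uniform $v$ satisfies $\bar P\lhd P_0$.

Put $H=\alpha\sqrt p\,Y$ in (W). In (C), put $H=\beta X^\top X$, where $\beta=\theta/(1+\theta)$. In both cases
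$$dP_v/dP_0\propto\exp(v^\top Hv/2).$$
The data can be sampled from $H$ without knowing $v$. In (C), take any $n\times p$ matrix $X_0$ with $\beta X_0^\top X_0=H$ and multiply it on the left by a Haar matrix.

Under $P_0$, write $H=U\operatorname{diag}(h)U^\top$, with $U$ Haar and independent of $h$. Let $\zeta>\max h_i$ solve $\sum_i(\zeta-h_i)^{-1}=1$, and define
$$\Sigma_h=\operatorname{diag}\big((\zeta-h_i)^{-1}\big).$$
Tilting by the likelihood ratio shows that under $P_v$:

1. The law of $h$ does not depend on $v$.
2. Given $h$, the law of $U$ is invariant under left multiplication by orthogonal maps fixing $v$.
3. Given $h$, the vector $U^\top v$ has law $\mathcal B(\Sigma_h)$.

We next check regularity. By contiguity, $h$ obeys the null semicircle or Marchenko–Pastur law, including convergence of the extreme eigenvalues.

In (W), the semicircle Stieltjes transform at $\alpha+1/\alpha$ equals $\alpha$. So $\zeta/p\to1+\alpha^2$, and the extreme values of $(\zeta-h_i)/p$ tend to $(1\pm\alpha)^2$.

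In (C), the Marchenko–Pastur Stieltjes transform at a point $x$ above the support is the smaller root $s$ of
$$\gamma xs^2-(x+\gamma-1)s+1=0.$$
At $x=(\gamma+\theta)/\beta$, the roots are $\beta/\gamma$ and $1/(\gamma+\theta)$. The first is smaller exactly when $\theta^2<\gamma$. Hence $\zeta/p\to1+\theta/\gamma$.

Put $\alpha=\theta/\sqrt\gamma<1$ in this case. The least value of $(\zeta-h_i)/p$ tends to $(1-\alpha)^2/(1+\theta)$. The greatest tends to $(1+\alpha)^2/(1+\theta)$ if $\gamma\le1$, and to $1+\theta/\gamma$ if $\gamma>1$.

All these limits lie in $(0,4)$. So with high probability $1/4\le p(\Sigma_h)_{ii}\le C$ for all $i$. For $\tau\le1/2$ this gives
$$p(\widetilde\Sigma_h)_{ii}\ge(1-3\tau^2)/4\ge1/16.$$
Thus, for a constant $b$ depending only on the model, both $\Sigma_h$ and $\widetilde\Sigma_h$ are regular with high probability. Call such an $h$ *good*.

### 5.3 The reduction

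Given an input subspace $V_0$ of dimension $r=o(p)$:

1. Add independent Gaussian vectors to obtain a subspace $V$ of dimension $R$.
2. Sample $h$ from its planted law, by simulating $P_{e_1}$.
3. If $h$ is good, sample the subspace $L$ in the definition of $\mathcal U(\widetilde\Sigma_h)$, and choose $U$ uniformly among orthogonal maps with $UL=V$. Otherwise choose $U$ Haar.
4. Output the data generated from $H=U\operatorname{diag}(h)U^\top$.

In step 3, $U$ is obtained by matching uniformly random orthonormal bases of $L$ and $V$, and of their orthogonal complements. All steps take polynomial time.

**Null input.** The subspace $V$ is uniform, so $U$ is Haar and independent of $h$. The output has law $\bar P\lhd P_0$.

**Planted input.** Fix $v$ and a good $h$. Let $\tilde v$ be the direction of $v+\tau z$. Since $\tilde v\in V$, the vector $U^\top\tilde v$ is uniform on the sphere of $L$. It therefore has law $\mathcal U(\widetilde\Sigma_h)$.

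The construction is rotation equivariant, so the law of $U^\top v$ does not depend on $v$. To compute that law, take $v$ uniform. The pair $(v,\tilde v)$ is then orthogonally invariant, hence exchangeable. Given $\tilde v$, the vector $v$ has law $T(\tilde v,\cdot)$ and is independent of $U$. Therefore
$$U^\top v\sim T\mathcal U(\widetilde\Sigma_h)\lhd\mathcal B(\Sigma_h),$$
by Lemma 9.

For fixed $v$, the law of our $U$ is also invariant under left multiplication by orthogonal maps fixing $v$. So the conditional law of the output given $(h,U^\top v)$ is the same as under $P_v$.

Lemma 9 holds along every sequence of good $h$, and hence uniformly over good $h$. The variables $h$ and $v$ have the same joint law in both experiments. Averaging over them and using Markov's inequality gives
$$\operatorname{Law}(v,\text{output})\ \lhd\ \pi(dv)\,P_v.\tag{4}$$

**Detection.** Run the assumed strong test on the output. Its false positive probability tends to zero because $\bar P\lhd P_0$. Its false negative probability tends to zero by (4).

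**Recovery.** Suppose $v$ is $k$-sparse with high probability, where $k=o(p)$. By (4), the assumed estimator still returns $|\langle\hat v,v\rangle|\ge a$ with high probability.

Let $x$ keep the $k'=\lceil4k/a^2\rceil$ largest coordinates of $\hat v$ in absolute value. The discarded coordinates are at most $1/\sqrt{k'}$ in size, so $|\langle x,v\rangle|\ge a/2$. Accept if $|\Pi_{V_0}x|\ge a/3$.

Gaussian concentration and a union bound over supports apply uniformly to all $k'$-sparse $x$ with $|x|\le1$. They show that $|\langle x,z\rangle|$, and under the null also $|\Pi_{V_0}x|$, are
$$O_P\Big(\sqrt{\big(r+k'\log(ep/k')\big)/p}\Big)=o_P(1).$$
So a null input is rejected with high probability. For a planted input, with high probability,
$$|\Pi_{V_0}x|\ge|\langle x,\tilde v\rangle|\ge\frac a{2\sqrt{1+\tau^2}}-o(1)>\frac a3.$$
This completes the proof of Theorem 3. ∎

**Remark.** For finitely supported i.i.d. priors of mean zero, Nagda and Wein [NW26] show that beating the error trade-off of linear spectral statistics in (W) yields subcritical strong detection in slightly superpolynomial time. Our reduction calls the detector once. So hardness of the planted vector problem against that running time also implies that linear spectral statistics are optimal among efficient tests.
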